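# A first-order phase transition between a fluid and a solid in the high-dimensional $N_3$ lattice gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hard-core $N_3$ lattice gas on $\mathbb Z^d$ has a first-order phase transition whenever $d$ is a sufficiently large power of two. At an activity $z_c\sim(\ln d)^2/4d$ the density jumps from about $\ln d/4d^2$ to about $(\ln d)^2/8d^2$. This is a true discontinuity in each such fixed dimension. Near $z_c$ the pressure is given, to relative accuracy $o(1/d)$, by the larger of two explicit branches: a fluid with three virial terms, and a partly filled Hamming-code crystal. The planar model is not covered.

Hard-core lattice gases order at high activity, and the way they do so is sensitive to the range of the exclusion. For nearest-neighbor exclusion the existence of a transition is classical [1], and series on the square lattice indicate that it is continuous [2]. Its location in high dimension was found recently by Hadas and Peled [3] and Keevash [4].

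In the $N_3$ model a particle excludes the first three shells of neighbors. Eisenberg and Baram [5], extending the work of Bellemans and Orban [6], gave series and transfer-matrix evidence for a density jump on the square lattice, and simulations agree [7]. The rigorous results concern high activity. Heilmann and Præstgaard [8] proved ordering. Jauslin and Lebowitz [9] proved that the high-density series converges, and noted that the order of the transition would require new techniques. A discontinuous hard-core transition has been proved on biregular trees [10]. We know of no earlier proof of a density jump for a model that excludes the first $k$ shells of $\mathbb Z^d$, for any $k$ and $d$.

In this letter we give such a proof for $k=3$. For $d\ge3$ the model forbids pairs of particles at squared distance 1, 2 or 3. Let $p(z)$ be the pressure per site and $\rho=zp'(z)$ the density. Put $\lambda=\ln d$ and consider the window

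$$0.24\,\lambda^2/d\le z\le0.26\,\lambda^2/d.\tag{1}$$

With $\Delta=2d(d-1)$ and $T=8\binom d3$, define $r$ by $r=ze^{-\Delta r}$, and set

$$P_f=r+\tfrac12\Delta r^2-Tr^3,\qquad P_s=\frac{\ln(1+z)}d,\qquad P=\max(P_f,P_s),\qquad \rho_f=\frac r2,\qquad\rho_s=\frac z{2d}.$$

In the window, $\lambda\le\Delta r=\lambda+O(\ln\lambda)$ and $P_f\sim\lambda^2/4d^2$. The derivative of $P_s-P_f$ in $\ln z$ is $(1+o(1))z/d$. The two branches therefore cross at a single point $z_*\sim\lambda^2/4d$.

**Theorem.** *There is $\varepsilon>0$ such that, if $d$ is a sufficiently large power of two, then $p=P/2+O(d^{-3-\varepsilon/2})$ in the window (1). Moreover, there is $z_c=z_*(1+O(d^{-1-\varepsilon/2}))$ such that in this window*

$$|\rho-\rho_f|\le2d^{-2-\varepsilon/5}\quad(z<z_c),\qquad|\rho-\rho_s|\le2d^{-2-\varepsilon/5}\quad(z>z_c).\tag{2}$$

*Either one-sided derivative may be used for $\rho$. In particular $p$ is not differentiable at $z_c$.*

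Table 1 lists the leading values at the transition.

**Table 1**

| $z_c$ | $p(z_c)$ | $\rho_f$ | $\rho_s$ | entropy gap per site |
|---|---|---|---|---|
| $\lambda^2/4d$ | $\lambda^2/8d^2$ | $\lambda/4d^2$ | $\lambda^2/8d^2$ | $\lambda^3/8d^2$ |

The last step of the proof is the reflection-positivity scheme of Kotecký and Shlosman [11], with blocks as in [3] and dominoes as in [4]. We also borrow the idea of sparse exposure from [3]. The scarcity of smooth modes in high dimension is exploited in [4] too.

The main new step is a stability inequality for the free energy. A wall across a unit cube cuts only a fraction $1/d$ of its bonds, so this inequality must be accurate beyond relative order $1/d$. That is why the third virial term is needed.

We fix a small $\varepsilon$ and then take $d$ large. Constants $C$ depend on neither, and $X\lesssim X'$ means $X\le\lambda^CX'$. An event is *overwhelming* if its complement has probability below every power of $1/d$. Our variables are polynomially bounded, so such complements can be ignored.

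A field written without an index is evaluated at the origin. For stationary fields put $\langle X,X'\rangle=E[XX']$, $\|X\|^2=E[X^2]$ and $\nabla X=X_{e_1}-X_{-e_1}$. The operators $B,A,A_3$ sum over first, second and third neighbors.

The *star* at a site is the set of its $2d$ nearest neighbors. It consists of $d$ *axes* of two sites each. Each pair of second neighbors lies in two stars. Each triangle of second neighbors lies in one star, and a star contains $T$ triangles. With $X^{(i)}=X_{e_i}+X_{-e_i}$ we have

$$\langle X,AX'\rangle=\tfrac12E\,Q(X,X'),\qquad Q(X,X')=\sum_{i\ne j}X^{(i)}X'^{(j)}.\tag{3}$$

In particular $A\ge-2d$. We shall use the functions

$$s(m)=m\ln\frac zm-(1-m)\ln(1-m),\qquad s_0(m)=m+m\ln\frac zm,\qquad J(v|v')=v\ln\frac v{v'}-v+v'.$$

They satisfy $s_0-m^2\le s\le s_0$. Also, $J(v|v')$ is at least $(\sqrt v-\sqrt{v'})^2$ and at least $(v-v')^2/(2\max(v,v'))$.

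We begin with the stability inequality, which holds for all large $d$. Let $\sigma$ be a random allowed configuration whose law is invariant under all lattice symmetries. Assume that the probability of $\sigma_0=1$, given all other sites, is at most $3z$. Let $F$ be the entropy per site plus $E[\sigma]\ln z$. We shall define a defect $D>0$ and prove

$$F\le P/2-D/30+O(d^{-3-\varepsilon/2}).\tag{4}$$

Take independent Bernoulli variables $\xi_x$ of mean $d^{-4}$. Expose $Y=(\xi,\xi\sigma)$ and put $\tau=(1-\xi)\sigma$. Let $\prec$ be the lexicographic order after an independent, uniformly random signed permutation of the coordinates. Define

$$m_x=\Pr(\tau_x=1\mid Y,\ \prec,\ \tau_y\text{ for }y\prec x)\le3z.$$

The entropy of $Y$ per site is $O(\lambda d^{-4})$, so the chain rule gives

$$F\le E\,s(m)+O(\lambda d^{-4}).\tag{5}$$

Write $A=A^-+A^+$ for the sums over earlier and later second neighbors. Let $h_x$ be the sum of $m_y$ over the earlier sites in all three shells of $x$. Call $x$ *open* if $\tau$ vanishes on these sites. If $x$ is not open then $m_x=0$. Products of the factors $(1-\tau_y)/(1-m_y)$ are martingales, whence

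$$E[\,1_{\rm open}\,e^{h}\mid Y,\prec]\le1,\qquad E[\,1_{\rm open}\,h\mid Y]\le\Pr(\text{not open}\mid Y).\tag{6}$$

We may thus assume $h\le10\lambda$ at open sites, at a cost $O(d^{-6})$ in the expectations below.

Put $\theta=d^{-1-\varepsilon}$. Split $m$ into a light part $l=m1_{m\le\theta}$, which will describe the fluid, and a heavy part $u=m-l$, which will describe the solid. A bar denotes expectation given $Y$ alone. Note that $E[m\mid Y,\prec]=\bar m$.

We compare $l$ with a family of martingales. Start $\ell_x$ at $r_x=\min(\bar l_x,r)$. At each earlier second neighbor $w$ of $x$ with $m_w\le\theta$, multiply it by $(1-\tau_w)/(1-m_w)$. Freeze it once it reaches $\lambda^2\theta$. Write $\ell_x(w)$ for its value just before $w$, and $\ell_x$ for its final value. Put

$$n_x=\ell_x-r_x,\qquad f=l-\bar l-n,\qquad g=u-\bar u,\qquad q=f+g.$$

Then $m-\bar m=n+q$ and $f=(l-\ell)-\overline{(l-\ell)}$.

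The masses of a star are $M^l=B\bar l=2dt$, $M^u=B\bar u$ and $M=M^l+M^u$. Call the star, and its center,

- *fluid* if $t\ge r/10$;
- *solid* if $t<r/10$ and $M^u\ge32\lambda/d$;
- *thin* otherwise.

Let $K=20d/\lambda$ and $a=\min(1,KM)$, so that $a=1$ unless the star is thin. Put $\omega=E[a_0a_{e_1}]$ and $\nu=E[(1-a_0)(1-a_{e_1})]$. With $\hat z=z/(1+z)$, let

$$\delta(v,v')=\min\{v+v',\ [(v-\hat z)^2+(v'-\hat z)^2]/z\}.$$

The defect is $D=d^{-4}+D_1+\dots+D_6$, with the terms of table 2. We call a quantity *negligible* if it is $o(D)+O(d^{-3-\varepsilon/2})$. By the arithmetic–geometric mean inequality, anything $\lesssim\sqrt\theta\,(D+\sqrt D/d)$ is negligible.

**Table 2**

| Term | Definition | What it measures |
|---|---|---|
| $D_1$ | $E\,\delta(u_{e_1},u_{-e_1})$ | departure from a crystal of period 2 |
| $D_2$ | $E[s_0(\bar l)-s_0(l)-lA^-l]$ | entropy lost by the fluid |
| $D_3$ | $E\,J(\bar l_{e_1}\vert t)$ | roughness of the fluid |
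| $D_4$ | $E[J(t\vert r)+\Delta(t-r)^2;\ \text{fluid}]$ | wrong fluid density |
| $D_5$ | $E[M^lM^u;\ \text{not thin}]$ | contact of fluid and solid |
| $D_6$ | $P\,(E[a;\ \text{thin}]+\nu)$ | unused volume |

The first task is to bound the fluctuations in terms of $D$. At an open site $s_0(l)+lh\le l\ln(z/\bar l)+\bar le^h$. So (6) gives

$$D_2\ge E[l(h-A^-l)]\ge0.\tag{7}$$

Next, $s_0(l)=l\ln(z/r_0)+\ell-J(l|\ell)-l\ln(\ell/r_0)$. If $l>0$ and $\ell$ is not frozen, then $\ln(\ell/r_0)\ge A^-l$. If $\ell$ is frozen, then $lA^-l\le10\lambda\theta\le J(l|\ell)/2$. Hence

$$E\,J(l|\ell)\le2D_2+2E\,J(\bar l|r_0)+O(d^{-6})\lesssim D.$$

The last step uses $J(\bar l|r_0)\lesssim(\sqrt{\bar l}-\sqrt r)_+^2$, and this square has mean at most $2D_3+2D_4$. Since $El=Et\le2r+2D_4$, the lower bounds on $J$ give

$$\|f\|^2\lesssim\theta D,\qquad E|l-\ell|+E|f|\lesssim D+\sqrt D/d.\tag{8}$$

The martingales $\ell_x$ are nearly independent. Consider a product of $k$ distinct ones. A step $w$ that updates $j\ge1$ factors multiplies its conditional mean by $(1-m_w)^{1-j}$. Two sites share at most $4d$ second neighbors, so

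$$\prod_i r_{x_i}\le E\Big[\prod_{i=1}^k\ell_{x_i}(w)\,\Big|\,Y,\prec\Big]\le r^ke^{4k^2d\theta}.\tag{9}$$

Take $k=\lfloor\lambda^2\rfloor$ and a set $\Gamma$ of at least $d$ sites. Bounding repeated factors by $2\lambda^2\theta$, we see that the $k$th moment of $\sum_\Gamma\ell_x(w)$ is at most $2(r|\Gamma|+2k\lambda^2\theta)^k$. Thus

$$\sum_{x\in\Gamma}\ell_x(w)\le6r|\Gamma|\quad\text{with overwhelming probability}.\tag{10}$$

This remains true if the freezing level is lowered.

Now consider $\sum_y\ell_y(w)$, summed over the earlier, or over the later, second neighbors of the origin. It is a martingale in $w\prec0$. Its step at $w$ has size at most $2Z_w$ and conditional variance at most $2l_wZ_w^2$, where $Z_w$ is the sum of the terms being updated. With overwhelming probability the following bounds hold.

- If $w$ shares a star with the origin, the updated sites lie in two stars, and $Z_w\lesssim1/d$ by (10). There are $O(d^2)$ such $w$, and their total variance is $\lesssim\theta$.
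- Any other $w$ updates at most six terms, so $Z_w\lesssim\theta$. Also $\sum_wl_wZ_w\le2\sum_y\max_w\ell_y(w)$. Each maximum is at most $r$ plus four times the sum of the $O(\lambda)$ versions of $\ell_y$ frozen at the levels $2^jr\le\lambda^2\theta$. By (10) the sum of the maxima is $\lesssim1$, so the total variance is again $\lesssim\theta$.

Freedman's inequality [12] says that a martingale with steps at most $v'$ deviates by $y$, with total conditional variance at most $v$, with probability at most $2e^{-y^2/2(v+v'y)}$. We stop our martingale before any of the above bounds fails. It follows that, with overwhelming probability,

$$\Big|\sum_y(\ell_y(0)-r_y)\Big|\lesssim\sqrt\theta.\tag{11}$$

Exposing $Y$ removes the smooth part of $q$. To see this, fix the order and label the coordinates accordingly. The Fourier symbols of $B$ and $A_3$ are the first and third elementary symmetric polynomials in the $2\cos k_j$. The symbol of $A^-$ is $\sum_ie^{-ik_i}\sum_{j>i}2\cos k_j$. By the Azuma–Hoeffding inequality there is a set $\Omega$ of frequencies, of measure below every power of $1/d$, outside which these three symbols are $\lesssim d^{1/2}$, $d^{3/2}$ and $d$ respectively, and $\sum_i4\sin^2k_i\ge d$.

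Put $\psi=\sigma(1-d^4\xi)$. Then $\tau-\psi$ is a function of $Y$, so $q=(\psi-\bar\psi)-(\tau-m)-n$. The fields $\psi$ and $\tau-m$ are centered and have uncorrelated values. Each $n_x$ is centered and is correlated with $O(d^4)$ others. Conditioning on $Y$ commutes with translations. Therefore the spectral mass of $q$ on $\Omega$ is $O(d^4|\Omega|)$, which can be ignored.

It follows that $\|q\|^2\le\|\nabla q\|^2\le2\|\nabla u\|^2+8\|f\|^2$. The definition of $\delta$ gives $\|\nabla u\|^2\le3zD_1$. With (8) we obtain

$$\|q\|^2,\ \|g\|^2\le12zD_1+o(zD),\qquad\|Bq\|\lesssim\sqrt D,\quad\|A^-q\|\lesssim\sqrt{dD},\quad\|A_3q\|\lesssim d\sqrt D.\tag{12}$$

We turn to the solid branch. Let $I=\{x:\bar u_x\ge z/2\}$. By (12), $\Pr(|g|\ge z/4)\le CD/z$. Also $\delta(v,v')\ge(v+v')/150$ whenever $\min(v,v')<3z/4$. These two facts give

$$E[u;\,0\notin I]\le CD,\qquad\Pr\big(0\in I,\text{ and }u_0u_{2e_1}=0\text{ or }2e_1\notin I\big)\le CD/z.\tag{13}$$

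Using (6) on $I$, and $h\le10\lambda$ off $I$, we get

$$\tfrac14E\,Q(u,u)\le E[uh]\lesssim D.\tag{14}$$

Write $Bu=\mu+R$, where $\mu=\max_iu^{(i)}\le6z$. Then $R^2\le Q(u,u)$, so $\|R\|^2\lesssim D$ and $Eu\lesssim d^{-2}+D$. We have $E|g|\le2E[u;0\notin I]+\|g\|(2Eu/z)^{1/2}$ and $M\le7z+2d(t-r)_++\bar R$. Hence

$$E|q|\lesssim D+\sqrt D/d,\qquad\|(M-7z)_+\|^2\lesssim D.\tag{15}$$

Put $\Psi(v)=\min(P_s,\,7\varepsilon\lambda v/d)$. We claim that

$$E\,s(u)\le E\,\Psi(M^u)-D_1/20+o(D).\tag{16}$$

Let $\kappa(u)=\varepsilon\min(u,16\lambda/d)$ and $\tilde s(u)=s(u)+10\lambda\kappa(u)1_{u<3z/4}$. Recall that $u=0$ or $\theta<u\le3z$, and note that $s''\le-1/3z$ on $(0,3z]$. For small $\varepsilon$ this gives

$$\tilde s(u)\le12\varepsilon\lambda u,\qquad\tilde s(u)\le\ln(1+z)-(u-\hat z)^2/7z.$$

Treating $I$ and its complement as for (14),

$$E[\kappa(u)h;\,u\ge3z/4]\le\frac{16\varepsilon\lambda}d\,(4+160\lambda)\frac{\|g\|^2}{z^2}+O(d^{-6})\le C\varepsilon D_1+o(D).$$

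Thus $E\,s(u)\le EU+C\varepsilon D_1+o(D)$, where

$$U=\frac1{2d}\sum_x\tilde s(u_x)-\frac12\sum_{y\prec x}\kappa(u_x)u_y.$$

The sums run over the star at the origin, the second over pairs on different axes. Let $\delta_\Sigma\le Bu$ be the sum of $\delta$ over the axes. Clearly $U\le6\varepsilon\lambda Bu/d$, so $U\le7\varepsilon\lambda Bu/d-\delta_\Sigma/14d$. We also have $U\le P_s-\delta_\Sigma/14d$, by two cases.

- If all $u_x\le16\lambda/d$, the pair term is $\varepsilon Q(u,u)/4$. Then $U\le14\varepsilon\lambda Bu/d-\varepsilon(Bu)^2/4\le225\varepsilon\lambda^2/d^2-\varepsilon\lambda Bu/d$.
- Otherwise keep only the pairs containing the site with the largest $u$. As $\kappa$ is concave, each site $y$ off its axis contributes at most $(6-8)\varepsilon\lambda u_y/d$. The axis itself contributes at most $P_s-\delta/14d$.

Jensen's inequality for $\Psi$ now proves (16), once $\varepsilon$ is small enough.

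For the fluid branch we need the pair terms to third order in $r$. Let $S=A^+-A^-$. Given $Y$ and the order, $n$ and $n+q$ have mean zero. Given $Y$ alone, $S\bar m$ has mean zero. Therefore

$$\begin{aligned}E[lA^-l]&=\tfrac12\langle\bar l,A\bar l\rangle+\langle n,A^-n\rangle+\langle f,An\rangle+\tfrac12\langle f,Af\rangle,\\E[lA^-m]&=\tfrac12\langle\bar l,A\bar m\rangle+\langle n,A^-n\rangle+\langle f,A^-n\rangle+\langle q,A^+n\rangle+\langle f,A^-q\rangle-\tfrac12\langle f,S\bar m\rangle.\end{aligned}\tag{17}$$

For a lower bound, only the first two terms of each line matter. The values $f_0,q_0$ are known before $\tau_0$ is revealed, so in their products with $n$ we may replace $n_y$ by $\ell_y(0)-r_y$. Those terms are negligible by (8), (11) and (15). By (8) and (12), $\langle f,Af\rangle\ge-2d\|f\|^2=-o(D)$ and $\langle f,A^-q\rangle=o(D)$. The last term is also $o(D)$, provided that $\|S\bar m\|^2\lesssim dD$.

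To check this, put $c_{ij}=\sum_\pm(\bar m_{e_i\pm e_j}-\bar m_{-e_i\pm e_j})$. Then $S\bar m=\sum_i\pm\sum_{j\text{ after }i}c_{ij}$, with independent random signs. Generate the permutation by independent uniform labels, and condition on the label of $i$. The inner sum then has mean square at most $(\sum_{j\ne i}c_{ij})^2+\sum_jc_{ij}^2$. Since $\sum_jc_{ij}=M_{e_i}-M_{-e_i}$,

$$\|S\bar m\|^2\le Cd\,\big(d\|\nabla\bar m\|^2+\|\nabla Bu\|^2+d^2\|\nabla t\|^2\big).$$

Each term in the bracket is $\lesssim D$:

- $\|\nabla\bar l\|^2\le8\theta D_3$ and $\|\nabla\bar u\|^2\le3zD_1$.
- $Bu=\mu+R$, and $\|\nabla\mu\|^2\le4d\|\nabla u\|^2$.
- $\|\nabla t\|\le2\sqrt r\,\|\nabla\sqrt t\|+2\|(t-r)_+\|$. Here $\|\nabla\sqrt t\|^2\le4D_3$, because the stars at $\pm e_1$ share a site.

It remains to evaluate $\langle n,A^-n\rangle$. Let $\ell^\circ$ equal $\ell$ before freezing and zero afterwards. Summing the covariances of the martingale steps gives

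$$\langle n,A^-n\rangle=E\sum_{0\prec y\prec x}\frac{l_0}{1-l_0}\,\ell_x^\circ(0)\,\ell_y^\circ(0),\tag{18}$$

where the sum is over the $T$ triangles whose first vertex is the origin.

Replace $l_0/(1-l_0)$ by $\ell_0$. By (10), the sum of $\ell_x(0)\ell_y(0)$ over the triangles is $\lesssim1/d$, so (18) increases by $\lesssim E|l-\ell|/d$. Removing the marks $\circ$ has the same cost. For this, translate the frozen vertex to the origin and use (10) again, noting that a frozen $\ell$ is at most $2|l-\ell|$.

By (9), what results is at least the mean of $\sum r_wr_xr_y$ over the triangles of one star. We have $r_x\le r$ and $E[r-r_{e_1};\text{fluid}]\le C\sqrt{r(D_3+D_4)}$. Since $Tr^2\lesssim1/d$,

$$\langle n,A^-n\rangle\ge Tr^3\Pr(\text{fluid})-\text{negligible}.$$

By (7), $E\,s_0(l)\le E\,s_0(\bar l)-\frac12E[lA^-l]-\frac12E[lA^-m]-\frac12D_2$. Inserting (17) and (3) gives

$$E\,s(l)\le E\big[s_0(\bar l)-\tfrac14Q(\bar l,\bar l)-\tfrac18Q(\bar l,\bar u)\big]-Tr^3\Pr(\text{fluid})-\tfrac12D_2+\text{negligible}.\tag{19}$$

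The two branches can now be compared star by star. We have $E\,s_0(\bar l)=E\,s_0(t)-D_3$ and $\frac14EQ(\bar l,\bar l)\ge\frac12\Delta E[t^2]-2d\theta D_3$. By (13),

$$E[M^lM^u-Q(\bar l,\bar u)]=2d\,E[\bar u_0(l_0+l_{2e_1})]\le Cd\theta D=o(D).$$

So (5), (16) and (19) yield

$$F\le EV-D_1/20-(D_2+D_3)/2+\text{negligible},$$

where

$$V=\phi(t)-Tr^31_{\rm fluid}-\tfrac18M^lM^u+\Psi(M^u),$$

$$\phi(t)=s_0(t)-\tfrac12\Delta t^2=P_f+Tr^3-J(t|r)-\tfrac12\Delta(t-r)^2.$$

Note also that $\phi(t)\le4\lambda t+ze^{-4\lambda}\le2\lambda M^l/d+d^{-4}$. There are three cases.

- In a fluid star $M^l\ge\lambda/10d$, so $\Psi\le M^lM^u/16$. Thus $V\le P_f-J(t|r)-\frac12\Delta(t-r)^2-M^lM^u/16$.
- In a solid star $\phi\le M^lM^u/16+d^{-4}$. Thus $V\le P_s-M^lM^u/16+d^{-4}$.
- In a thin star $\phi\le0.05\lambda^2/d^2$ and $\Psi\le224\varepsilon\lambda^2/d^2$. Thus $V\le\min(2\lambda M/d,\ 0.1\lambda^2/d^2)+d^{-4}\le aP/2+d^{-4}$.

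Since $Ea=(1+\omega-\nu)/2$, we conclude that

$$F\le P/2+P\omega/2-D/20+\text{negligible}.\tag{20}$$

To finish (4), we use the first and third shells to show that $P\omega$ is negligible. Put $b=\min(1,K\bar m)$. Then $a\le Bb\le KM$, and $\omega\le\langle b,B^3b\rangle/2d$. Three steps either use distinct axes, or include two opposite steps, or include two equal steps. Hence

$$P\omega\le\frac Cd\langle\bar m,A_3\bar m\rangle+\frac{C\lambda}d\,E[(b_0+b_{2e_1})M].\tag{21}$$

Martingales at sites of opposite parity are never updated together, so $\langle n,A_3n\rangle=0$. Thus $\langle\bar m,A_3\bar m\rangle=\langle m,A_3m\rangle-\langle2n+q,A_3q\rangle$. By (7) and (14), $\langle m,A_3m\rangle\lesssim D$. Since $\|n\|\lesssim\sqrt\theta/d$, the first term of (21) is negligible by (12).

For the second term, use $\bar l_y\le2t_{e_1}+2J(\bar l_y|t_{e_1})$ at $y=0$ and $y=2e_1$. With (13) this gives

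$$b_0+b_{2e_1}\le2\cdot1_{0\in I}+\beta+4Kt_{e_1},\qquad0\le\beta\le2,\quad E\beta\le CKD.$$

We bound the three contributions to (21) in turn.

- At most one earlier nearest neighbor of the origin is occupied, and each neighbor is earlier with probability $1/2$. So $E[M;0\in I]=E[B\tau;0\in I]\le2\Pr(0\in I,\text{ not open})\le CD/z$. The contribution is $O(D/\lambda)$.
- We have $M\le7za+(M-7z)_+$. By (15), $\beta$ contributes $\lesssim D/\sqrt d$.
- The last contribution is at most $CE[M_{e_1}M_0]/d\lesssim(z^2\omega+z\sqrt D+D)/d$. Its first part is $o(P\omega)$ and the rest is negligible.

So $P\omega$ is negligible, and (4) is proved. Applying (4) to a limit of torus Gibbs measures gives $p\le P/2+O(d^{-3-\varepsilon/2})$.

We next show that both branches are lower bounds. When $d$ is a power of two, the extended Hamming code [13] consists of $2^d/2d$ binary words with mutual Hamming distance at least 4. Every subset of its preimage in $\mathbb Z^d$ is an allowed configuration, so $p\ge P_s/2$. This is the only use of the assumption that $d$ is a power of two.

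For the fluid, fill the even sites of a large box in lexicographic order. Run the martingales with $r_x=r$ on these sites and $r_x=0$ elsewhere. Occupy $x$ with conditional probability $m_x=\ell_x1_{\ell_x\le\theta}$. The configuration obtained is allowed, and the proofs of (9)–(11) and (18) apply.

By (11), with overwhelming probability $h\le A^-\ell\le\Delta r/2+1$. In that case $\ell\le re^{(1+2\theta)h}\le C\sqrt{rz}<\theta$, so $m=\ell$. We always have $s(m)\ge m(1+\Delta r-(1+2\theta)h-\theta)$. By (9) and (18), $E[mh]\le\frac12\Delta r^2+Tr^3(1+Cd\theta)$. Hence $E\,s(m_x)\ge P_f-O(d^{-3-\varepsilon/2})$ at every even site. The Gibbs variational inequality now completes the proof of

$$p=P/2+O(d^{-3-\varepsilon/2}).\tag{22}$$

The discontinuity will come from the structure of nearly optimal states. Suppose that $D=O(d^{-3-\varepsilon/2})$. For a unit cube $\Lambda=x+\{0,1\}^d$, let $N_\Lambda$ be the density of $\sigma$ in it. Let $\chi_\Lambda$ be twice the fraction of its sites that are fluid. We claim that

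$$\begin{gathered}E|\chi_\Lambda-\chi_{\Lambda+e_1}|\lesssim d^{-1-\varepsilon/2},\qquad E\operatorname{dist}(\chi_\Lambda,\{0,1\})\lesssim d^{-\varepsilon/2},\\E|N_\Lambda-\rho_f\chi_\Lambda-\rho_s(1-\chi_\Lambda)|\lesssim d^{-2-\varepsilon/2}.\end{gathered}\tag{23}$$

If two stars share a site, the probability that exactly one is fluid is at most $C(D_3+D_4)/r\lesssim d^{-1-\varepsilon/2}$. Two sites of $\Lambda$ of equal parity are joined by at most $d$ such steps. Of two adjacent sites exactly one is thin, except with probability at most $\omega+2D_6/P\lesssim1/d$. These facts prove the first line of (23). They also show that the fraction of thin sites in $\Lambda$ is $1/2$, up to a mean error $\lesssim1/d$.

For the second line we need

$$E|M-2dr1_{\rm fluid}-2z1_{\rm solid}|\lesssim d^{-1-\varepsilon/2}.\tag{24}$$

The terms $D_4,D_5,D_6$ control everything here except $M^u$ on solid stars. On those stars $|M^u-2\hat z|\lesssim\operatorname{dist}(M^u,\{0,2\hat z\})$. So (24) follows from

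$$E\operatorname{dist}(Bu,\{0,2\hat z\})^2\le12zdD_1+2\|R\|^2\lesssim D,\qquad\|Bu-M^u\|\le\|Bq\|+2d\|f\|\lesssim d^{-1-\varepsilon/2}.$$

Finally, compare $N_\Lambda$ with the average of $M/2d$ over $\Lambda$. We have $E|\sigma-\tau|\le d^{-4}$. The cube average of $\tau-\bar m=\psi-\bar\psi$ has variance at most $d^42^{-d}$. With $y=\sum_j\sin^2(k_j/2)$, cube averaging has a symbol of modulus at most $e^{-y/2}$, while $1-B/2d$ has symbol $2y/d$. The cube average of $\bar m-M/2d$ therefore has norm at most $C\|\bar m\|/d\lesssim d^{-5/2}$. This proves (23).

We now pass to the Gibbs measure on a torus of side $L$ divisible by 8. Excluded pairs differ by at most one in each coordinate. So, given two opposite coordinate planes of sites, the two halves of the torus are independent and have mirror-image laws. The measure is thus reflection positive through sites.

A *block* is a translate of $\{0,1,2\}^d$ by $2\mathbb Z^d$. Its density is the average of $N_\Lambda$ over its $2^d$ unit cubes. A *domino* consists of two blocks with a common face, with densities $N_1,N_2$. Put $\gamma=d^{-2-\varepsilon/5}$. Call the domino *good* if $N_1$ and $N_2$ are within $\gamma$ of the same one of $\rho_f,\rho_s$, and *bad* otherwise.

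Tile the torus by parallel dominoes. For a function $G\ge0$ on one domino, let $G^*$ be the product of its reflected copies over the tiling. The chessboard estimate [14] states that the expected product of such functions $G_j$, reflected into distinct dominoes of the tiling, is at most $\prod_j(EG_j^*)^{2^{d+1}/L^d}$.

The indicator of a bad domino is at most $\exp(2^{d+1}d^{-5})$ times the sum of the functions

$$G=\exp\big(-2^d|N_1-\varrho_1|-2^d|N_2-\varrho_2|\big).$$

Here $\varrho_1,\varrho_2$ run over the multiples of $d^{-5}$ in $[0,1]$ that are not both within $\gamma/2$ of the same one of $\rho_f,\rho_s$. We claim that each of these functions satisfies

$$\limsup_{L\to\infty}L^{-d}\ln EG^*<-d^{-4}.\tag{25}$$

Suppose not. Weight the torus measure by $G^*$, and take a weak limit along a sequence attaining the upper limit. The limit law has period 4. Apply to it a uniformly random lattice symmetry modulo $4\mathbb Z^d$. Adding a particle changes $\ln G^*$ by at most 1, so conditional occupation probabilities are at most $ez$. The symmetrized law therefore obeys (4).

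Entropy per site is affine and upper semicontinuous [15]. Hence, with the expectation taken before symmetrizing,

$$F-\tfrac12E\big(|N_1-\varrho_1|+|N_2-\varrho_2|\big)\ge p-d^{-4}.$$

By (4) and (22), both $D$ and this expectation are $O(d^{-3-\varepsilon/2})$.

Undo the random symmetry. Then (23) holds on average over the positions of the cubes and the directions of the steps. Choose a domino uniformly within a period, and two of its unit cubes independently. Join them by changing one coordinate at a time. Each coordinate takes at most three steps, and the law of each step is at most $C$ times the uniform law on steps in that direction. So the two values of $\chi$ differ by $\lesssim d^{-\varepsilon/2}$ in the mean.

By (23), $N_1$ and $N_2$ are then within mean distance $\lesssim d^{-2-\varepsilon/2}$ of a common, possibly random, element of $\{\rho_f,\rho_s\}$. This contradicts the choice of $\varrho_1,\varrho_2$ and proves (25).

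It follows that, for large $L$, any $k$ dominoes of one tiling are all bad with probability at most $\eta^k$, where $\eta=\exp(-2^dd^{-4})$.

Suppose two blocks in a two-dimensional coordinate plane are not joined in it by good dominoes. Then a contour of bad dominoes surrounds one of them or winds around the torus. At least a quarter of the contour belongs to a single tiling. The Peierls sum bounds the probability of this by $C\eta^{1/4}+o(1)$ as $L\to\infty$. Any two blocks can be linked through at most $d$ such planes. So the mean distance of the total density from $\{\rho_f,\rho_s\}$ is at most $\gamma+Cd\eta^{1/4}+o(1)\le2\gamma$.

Wherever $p$ is differentiable, the total density converges in probability to $\rho(z)$. Thus $\rho(z)$ lies within $2\gamma$ of $\rho_f$ or of $\rho_s$. Throughout the window these two ranges lie on opposite sides of $\lambda^{3/2}/d^2$, and $\rho$ is nondecreasing. Hence (2) holds for some $z_c$ in the window.

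Between $z_c$ and $z_*$, the derivatives of $p$ and $P/2$ in $\ln z$ differ, with a fixed sign, by at least $\lambda^2/10d^2$. By (22) this forces $z_c=z_*(1+O(d^{-1-\varepsilon/2}))$. In particular $z_c$ is interior to the window, and the theorem is proved. ∎

In summary, the $N_3$ lattice gas has a first-order transition in infinitely many finite dimensions, and its density rises there by a factor $(\frac12+o(1))\ln d$. Limits from the two sides give translation-invariant Gibbs states of different densities at $z_c$. The words fluid and solid refer to the local structure found above. In both, the particles locally occupy one parity class, and we have not classified the Gibbs states. The method needs large $d$ and a perfect code. The order of the transition in the plane, and the super-cooled and glassy states proposed in [5], remain without proof.
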